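\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Wp}{\mathcal{W}^{+}}
\newcommand{\leaf}{\mathcal{L}}
\newcommand{\Hd}{\mathcal{H}^{d}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\textbf{QED}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}
\title{Entropy Formula and SRB Property for the\\ Stochastic Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
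\noindent
The two-dimensional Navier--Stokes equations on the torus are considered, with a smooth
deterministic force and a white noise acting on finitely many Fourier modes. Under the
bracket condition of Hairer and Mattingly we prove, at every viscosity and for every ergodic
stationary measure, that the entropy equals the sum of the positive Lyapunov exponents.
If there are $d\geq1$ such exponents, then the sample measures have the
Sinai--Ruelle--Bowen (SRB) property and vanish on all sets of zero $d$-dimensional
Hausdorff measure. Results of this kind were obtained by Ledrappier and Young in finite
dimension, where the stationary measure has a density.

The statements follow from a general theorem on random maps of a Hilbert space. The density
is replaced by the assumption that the derivative of the map with respect to the noise has
dense range. No hyperbolicity is assumed, and zero exponents are allowed.
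\end{abstract}

\section{Introduction}

This paper deals with the relation between entropy, Lyapunov exponents and the geometry of
statistical states for a randomly forced two-dimensional fluid. The fluid fills a torus,
and the random part of the force may act on as few as four real Fourier modes. The objects
of interest are the sample measures $\mu_\omega$, which give the law of the stationary
solution when the realization $\omega$ of the noise is known. In the description of
turbulence put forward by Eckmann and Ruelle \cite{ER}, physically relevant states are
expected to be smooth along unstable manifolds, which is the SRB property, and to satisfy
Pesin's formula
\begin{equation}\label{pesin}
h_\mu=\sum_i\max(\lambda_i,0),
\end{equation}
where $h_\mu$ is the entropy and the $\lambda_i$ are the Lyapunov exponents.

For random diffeomorphisms of a compact manifold, Ledrappier and Young \cite{LY1} proved
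both properties whenever the stationary measure is absolutely continuous. This is the
closest earlier result. Formula (\ref{pesin}) was extended to $\R^n$ in \cite{Bi}, and a
geometric proof of the SRB property was given in \cite{BY2}. The finite-dimensional theory
has been applied to Galerkin truncations of the Navier--Stokes equations \cite{HZ}, which
have a positive exponent at small viscosity \cite{BP}. All these arguments start from
Lebesgue measure on the phase space.

In infinite dimension, exponents and unstable manifolds are available \cite{Ru2,LL}.
The inequality $\leq$ in (\ref{pesin}), and the equivalence of equality with the SRB
property, are known under additional hypotheses \cite{Th,LS,BY1}. These results
characterize SRB measures but do not produce them. Existence has been proved for partially
hyperbolic attractors \cite{LLL1} and for periodically kicked equations near a Hopf
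bifurcation \cite{LWY}; see the survey \cite{Yo}. For the stochastic Navier--Stokes
equations one knows that the stationary measure is unique \cite{HM1} and that
finite-dimensional projections have densities \cite{MP}. The projective dynamics has been
studied recently in \cite{LLL2,PR}. To our knowledge it has remained open whether the
theorem of \cite{LY1} holds for these equations.

The way around the missing Lebesgue measure has a parallel in Taflin's study of bond markets
\cite{Ta}, whose language of hedging we borrow. There the operator which turns a portfolio into a martingale integrand is
compact, so some claims cannot be hedged. Its range is nevertheless dense when its adjoint
is injective, and exact hedging is recovered on a suitably restricted class of claims.
In our setting a portfolio is a shift of the noise during one unit of time, and a claim is
a displacement of the state. The hedging operator is again compact with dense range. We
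restrict the claims to the unstable subspace. These can be hedged with finitely many
shifts, up to an error in the remaining directions which the dynamics makes negligible.
The Gaussian law of these shifts then plays the part of Lebesgue measure.

Our first purpose is to derive the SRB property from this observation
(Theorem \ref{th srb}). The hedge is placed in the remote past. In the limit it disappears
from the noise and leaves behind a displacement along the unstable manifold.

Our second purpose is to prove (\ref{pesin}) (Theorem \ref{th entropy}). The proof is
direct, and does not use the equivalence mentioned above.

Our third purpose is to verify the hypotheses for the Navier--Stokes equations
(Theorem \ref{th ns}). We do not prove that these equations have a positive exponent
(Remark \ref{rem open}).

Several ingredients are classical. Pushing disks forward goes back to Pesin and Sinai
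\cite{PS} and is used for random maps in \cite{BY2}. The lower bound on the entropy follows
the plan of Ma\~n\'e \cite{Ma}, and the upper bound that of Ruelle \cite{Ru1}. Density of
the range is due to Mattingly and Pardoux \cite{MP}. It was used to control finitely many
directions, for a different purpose, in \cite{HM1}.

The theorems are stated in \S\ref{results} and proved in \S\ref{proofs}.
Appendix \ref{app} contains the construction of charts and the estimates on the equation.

\section{Random maps and the Navier--Stokes equations}\label{maps}

Let $H$ be a real separable Hilbert space, with norm $\|\cdot\|$ and closed balls $B(x,r)$.
Let $\Omega_0$ be the Banach space of continuous paths $[0,1]\to\R^m$ starting at $0$,
equipped with Wiener measure, and let $\mathcal C\subset\Omega_0$ be the Cameron--Martin
space. We are given a continuously Fr\'echet differentiable map $f:H\times\Omega_0\to H$.
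With independent Brownian paths $\omega_n$, the recursion
\begin{equation}\label{chain}
x_{n+1}=f(x_n,\omega_n)
\end{equation}
defines a Markov chain. We fix an ergodic stationary probability measure $\mu$ of this
chain.

Let $\Z$ be the set of all sequences $z=(x_n,\omega_n)_{n\in\mathbb Z}$ satisfying
(\ref{chain}). It is a Polish space for the product topology. Let $\Pb$ be the law on $\Z$
of the stationary chain. The shift $T$ is invertible, preserves $\Pb$ and is ergodic
(cf.\ \cite{Ki}). We call $\omega=(\omega_n)_{n\in\mathbb Z}$ the noise of $z$, and set
$\Wp=\sigma(\omega_n:n\geq0)$. The \emph{sample measure} $\mu_\omega$ is the conditional
law of $x_0$ given $\omega$. We write
$$
f_z^n=f(\cdot,\omega_{n-1})\circ\dots\circ f(\cdot,\omega_0),\qquad
A^n(z)=Df^n_z(x_0),\qquad A=A^1 .
$$
The \emph{hedging operator} $\mathcal B(z):\mathcal C\to H$ is
\begin{equation}\label{hedge}
\mathcal B(z)h=D_\omega f(x_{-1},\omega_{-1})h .
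\end{equation}

Fix a countable dense set $\mathcal D\subset H$. For $S\subset H$, let $N(S,r)$ be the
least number of closed balls of radius $r$ with centers in $\mathcal D$ which cover $S$.
When a minimal cover or a center has to be chosen, we take the first one in a fixed
enumeration. The sets to be covered will be continuous images of balls. Since a cover by
finitely many closed balls can be tested on a countable dense subset, all these choices are
Borel. The letter $C$ denotes constants which may change from line to line.

\begin{condition}\label{c1}
There are a Banach space $V$ continuously embedded in $H$ and a number $\alpha>0$, such
that the unit ball $V_1$ of $V$ satisfies $\log N(V_1,1/R)\leq CR^\alpha$ for $R\geq1$.
There are random variables $L_n\geq1$ on $\Z$, $n\geq1$, with finite moments of all orders,
such that almost surely:\\
a) $\|f^n_z(x)-x_n\|_V\leq L_n\|x-x_0\|$ whenever $\|x-x_0\|\leq2$,\\
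b) $\|Df^1_z(x)-A(z)\|\leq L_1\|x-x_0\|$ whenever $\|x-x_0\|\leq1/L_1$,\\
c) $A(z)$ is injective.
\end{condition}

By a), the image of the unit ball under $A(z)$ lies in the closure of $L_1V_1$. Thus $A(z)$
is compact and $\|A\|\leq CL_1$. Also by a),
\begin{equation}\label{cover}
\log N\big(f^n_z(B(x_0,2s)),s/2\big)\leq CL_n^\alpha,\qquad 0<s\leq1 .
\end{equation}
The next condition corresponds to approximate completeness in \cite{Ta}.

\begin{condition}\label{c2}
The range of $\mathcal B(z)$ is dense in $H$ for almost every $z$.
\end{condition}

We now introduce the equation. Let $H$ be the space of real square integrable functions of
mean zero on $\R^2/(2\pi\mathbb Z)^2$. Let $\mathcal Kw$ be the divergence-free velocity of
mean zero with vorticity $w$, and put $b(u,v)=-\mathcal Ku\cdot\nabla v$. The vorticity
satisfies
\begin{equation}\label{ns}
dw=(\nu\Delta w+b(w,w)+g)\,dt+Q\,dW .
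\end{equation}
Here $\nu>0$, the function $g\in H$ is smooth, and $W$ is a Brownian motion in $\R^m$.
We are given a finite symmetric set $Z_0\subset\mathbb Z^2\setminus\{0\}$. The columns
$Q_1,\dots,Q_m$ of $Q$ are nonzero multiples of the functions $\cos(k\cdot x)$ and
$\sin(k\cdot x)$, with one such pair for each pair $\pm k$ in $Z_0$.

\begin{condition}\label{c3}
The set $Z_0$ generates the group $\mathbb Z^2$ and contains two vectors of different
lengths.
\end{condition}

This is the condition of \cite{HM1}. It holds for $Z_0=\{\pm(1,0),\pm(1,1)\}$.

We use the following standard facts (cf.\ Ch.~2 of \cite{KS}). Written for $w-QW$, equation
(\ref{ns}) has a unique solution for every continuous path $W$ and every $w_0\in H$. This
solution belongs to $C([0,t],H)\cap L^2(0,t;H^1)$, depends smoothly on $(w_0,W)$, and is
smooth in space at positive times. We let $f(w_0,W)=w_1$. Stationary measures exist. For
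$g=0$, under Condition \ref{c3}, there is only one and it is mixing \cite{HM1,HM2}.

\begin{proposition}\label{prop ns}
For equation (\ref{ns}), Condition \ref{c1} holds for every ergodic stationary measure of
the chain (\ref{chain}). Condition \ref{c3} implies Condition \ref{c2}.
\end{proposition}

The proof is in Appendix \ref{app}. Formula (\ref{duhamel}) there shows that
$\mathcal B(z)$ is a Hilbert--Schmidt operator, so it is never onto.

\section{Exponents, unstable leaves and entropy}\label{objects}

Condition \ref{c1} is assumed throughout this section. A positive measurable function $u$
on $\Z$ is \emph{tempered} if $n^{-1}\log u(T^nz)\to0$ almost surely as $n\to\pm\infty$.
We use the multiplicative ergodic theorem for compact injective cocycles in the following
form \cite{Ru2,LL}.

\begin{theorem}\label{met}
There are constants $\lambda_1\geq\lambda_2\geq\cdots$ in $[-\infty,\infty)$, tending to
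$-\infty$, such that the singular values of $A^n(z)$ satisfy
$n^{-1}\log s_i(A^n(z))\to\lambda_i$ almost surely. Let $d$ be the number of positive
$\lambda_i$ and let $\Sigma$ be their sum. If $d\geq1$, then there is a measurable splitting
$H=E(z)\oplus F(z)$, with $\dim E(z)=d$ and with projections $\pi^E,\pi^F$ of tempered norm,
such that almost surely $A(z)E(z)=E(Tz)$, $A(z)F(z)\subset F(Tz)$, and
$$
\lim\tfrac1n\log\|A^{-n}(z)\|=-\lambda_d,\qquad
\limsup\tfrac1n\log\|A^n(z)|_{F(z)}\|\leq0,
$$
$$
\lim\tfrac1n\log\big|\det A^n(z)|_{E(z)}\big|=\Sigma .
$$
Here $A^{-n}(z)$ is the inverse of $A^n(T^{-n}z):E(T^{-n}z)\to E(z)$.
\end{theorem}

Determinants, and the Lebesgue measure $\vol$ on $E(z)$, refer to the scalar product of $H$.

Suppose that $d\geq1$ and write $\lambda=\lambda_d$. The \emph{unstable leaf} $\leaf(z)$ is
the set of $z'\in\Z$ which have the same noise as $z$ and satisfy
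\begin{equation}\label{leaf}
\limsup_{n\to\infty}\tfrac1n\log\|x_{-n}(z')-x_{-n}(z)\|\leq-\lambda/2 .
\end{equation}
The leaves partition $\Z$, and $T\leaf(z)=\leaf(Tz)$. The set $x_0(\leaf(z))\subset H$ is
the unstable manifold of $z$. Let $\Hd$ be the $d$-dimensional Hausdorff measure on $H$.
A set $S\subset\Z$ is called \emph{thin at} $z$ if
$$
\Hd\big(x_0(S\cap\leaf(z))\big)=0 .
$$

Put $\eps=\min(\lambda,1)/100$ and $\theta=\lambda-2\eps$. Choose $\delta\in(0,1/4]$ with
\begin{equation}\label{delta}
e^{\theta}+\delta\leq e^{\lambda-\eps},\qquad e^\eps+\delta\leq e^{2\eps}.
\end{equation}
We need the usual Lyapunov charts. Their construction is recalled in Appendix \ref{app}.

\begin{lemma}\label{charts}
On an invariant Borel set $\Z_0$ of full measure, there are a Borel family of norms
$|\cdot|_z$ on $H$ and a Borel function $\ell\geq1$ with the following properties.\\
i) $|q|_z=\max(|\pi^Eq|_z,|\pi^Fq|_z)$ and $\frac12\|q\|\leq|q|_z\leq\ell(z)\|q\|$.
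Moreover $e^{-\eps}\leq\ell(Tz)/\ell(z)\leq e^\eps$.\\
ii) $|A(z)u|_{Tz}\geq e^{\lambda-\eps}|u|_z$ for $u\in E(z)$, and
$|A(z)v|_{Tz}\leq e^\eps|v|_z$ for $v\in F(z)$.\\
iii) Let $r(z)=\delta/\ell(z)$ and $R_z(p)=f^1_z(x_0+p)-x_1-A(z)p$. If $|p|_z\leq r(z)$,
then $|DR_z(p)q|_{Tz}\leq\ell(z)|p|_z|q|_z$ for all $q\in H$.
\end{lemma}

Finally, let $\Ent$ denote Shannon entropy. For a finite Borel partition $\xi$ of $H$, let
$\xi_j$ be the cell containing $x_j$ and let $\xi_0^n=(\xi_0,\dots,\xi_n)$. The entropy of
the random system \cite{Ki} is
\begin{equation}\label{entropy}
h_\mu=\sup_\xi h(\xi),\qquad h(\xi)=\lim_{n\to\infty}\tfrac1n\Ent(\xi_0^{n-1}\,|\,\Wp).
\end{equation}
The limit exists by subadditivity. Thus $h_\mu$ is the rate at which the motion produces
information for an observer who knows the force.

\section{Main results}\label{results}

The first result says that the unstable manifolds, with their $d$-dimensional volume,
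determine the null sets of $\Pb$.

\begin{theorem}\label{th srb}
Let Conditions \ref{c1} and \ref{c2} hold and let $d\geq1$. A Borel set $S\subset\Z$
satisfies $\Pb(S)=0$ if and only if it is thin at almost every $z$.
\end{theorem}

\begin{corollary}\label{cor dim}
Under the same hypotheses, for almost every $\omega$, the measure $\mu_\omega$ vanishes on
every Borel set of zero $\Hd$-measure. In particular it has no atoms, and every Borel set
of positive $\mu_\omega$-measure has Hausdorff dimension at least $d$.
\end{corollary}

The entropy formula holds whatever the signs of the exponents. We set $\Sigma=0$ if $d=0$.

\begin{theorem}\label{th entropy}
Condition \ref{c1} implies $h_\mu\leq\Sigma$. If Condition \ref{c2} also holds, then
$h_\mu=\Sigma$.
\end{theorem}

Together with Proposition \ref{prop ns}, these statements give the result for the fluid.

\begin{theorem}\label{th ns}
Let $\nu>0$, let $g$ be smooth and let Condition \ref{c3} hold. Then every ergodic
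stationary measure of the time-one chain of (\ref{ns}) satisfies Pesin's formula
(\ref{pesin}). In particular $h_\mu>0$ if and only if $\lambda_1>0$. In that case the
conclusions of Theorem \ref{th srb} and Corollary \ref{cor dim} hold.
\end{theorem}

Three remarks complete this section.

\begin{remark}\rm
For (\ref{ns}) the maps $f(\cdot,\omega_0)$ are injective by backward uniqueness, so a leaf
can be identified with its unstable manifold. Theorem \ref{th srb} is then the SRB property,
stated without choosing a partition. Indeed, take a measurable partition subordinate to the
leaves. The singular parts of its conditional measures are carried by a Borel set which has
zero volume in each atom. A leaf contains only countably many atoms of positive volume, so
this set can be taken thin. By the theorem it is null.
\end{remark}

\begin{remark}\rm
Condition \ref{c2} cannot be omitted. If $Q=0$ and $\mu$ is the Dirac mass at a linearly
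unstable steady flow, then Condition \ref{c1} holds and $h_\mu=0<\Sigma$.
\end{remark}

\begin{remark}\label{rem open}\rm
Positivity of $\lambda_1$ for (\ref{ns}) at small viscosity is expected, and is known for
Galerkin truncations \cite{BP}. We do not prove it for the full equation.
Theorem \ref{th ns} shows that it is equivalent to positivity of the entropy. Nor do we
prove the Kaplan--Yorke formula for the dimension of $\mu_\omega$, which in finite dimension
is the subject of \cite{LY2}.
\end{remark}

\section{Proofs}\label{proofs}

Until the end of the proof of Corollary \ref{cor dim}, we assume Conditions \ref{c1} and
\ref{c2} and $d\geq1$. When $z\in\Z_0$ is fixed, the subscript $j$ on
$E,A,R,\ell,r,|\cdot|$ refers to the point $T^jz$. A vector $q$ is \emph{horizontal} at time
$j$ if $|\pi^Fq|_j\leq|\pi^Eq|_j$. A \emph{chart orbit} on an interval of integers is a
sequence $(p_j)$ with $|p_j|_j\leq r_j$ and $x_{j+1}+p_{j+1}=f(x_j+p_j,\omega_j)$.

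\begin{lemma}\label{cones}
i) Let $|p|_j,|p'|_j\leq r_j$. Suppose that either $q=p-p'$ and
$\tilde q=f(x_j+p,\omega_j)-f(x_j+p',\omega_j)$, or $q$ is arbitrary and
$\tilde q=D_xf(x_j+p,\omega_j)q$. Then $|\pi^F\tilde q|_{j+1}\leq e^{2\eps}|q|_j$. If $q$ is
horizontal, then so is $\tilde q$, and $|\tilde q|_{j+1}\geq e^\theta|q|_j$.\\
ii) Let $(q_j)$ be the difference of two chart orbits on $[a,c]$, with $\pi^Eq_c=0$. Then
$|q_j|_j\leq e^{2\eps(c-a)}|q_a|_a$ for $a\leq j\leq c$.
\end{lemma}

\noindent\textbf{Proof:} By Lemma \ref{charts} iii), $|\tilde q-A_jq|_{j+1}\leq\delta|q|_j$.
Statement i) now follows from Lemma \ref{charts} ii) and (\ref{delta}). In ii), if some $q_j$
were horizontal and nonzero, then so would be $q_c$, which is impossible. Hence
$|q_j|_j=|\pi^Fq_j|_j$ for all $j$, and the first inequality of i) gives the result. \qed

\medskip
We next choose the hedge. Fix a countable family of $\mathcal C$-orthonormal $d$-tuples
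$\bh=(h_1,\dots,h_d)$ of smooth paths, dense among all orthonormal $d$-tuples. Given $\bh$
and $y\in\R^d$, let $z^y\in\Z$ be obtained from $z$ by adding $\sum y_ih_i$ to $\omega_{-1}$
and recomputing $x_n$ for $n\geq0$. All other coordinates are unchanged. Then
$(z^y)^{y'}=z^{y+y'}$.

Let $Y(z)\in\R^d$ have components $\int_0^1\dot h_i\cdot d\omega_{-1}$, defined for every
path by integration by parts. Then $Y(z^y)=Y(z)+y$, and $Y$ is a standard Gaussian vector
independent of $z^{-Y(z)}$. In particular, for Borel $\Phi\geq0$,
\begin{equation}\label{cm}
\Ex\,\Phi(z^y)=\Ex\big[\Phi(z)\,e^{y\cdot Y(z)-|y|^2/2}\big].
\end{equation}
For $z\in\Z_0$ and $j\geq0$ put
$$
p_j(y)=x_j(z^y)-x_j(z),\qquad\Lambda=\pi^EDp_0(0):\R^d\to E_0 .
$$
For an integer $M\geq1$, let $G(\bh,M)$ be the Borel set of $z\in\Z_0$ such that
$|Y(z)|\leq M$ and, for all $|y|\leq1/M$ and $\eta\in\R^d$,
\begin{equation}\label{good}
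|\eta|\leq M|\Lambda\eta|_0,\qquad
|Dp_0(y)\eta-\Lambda\eta|_0\leq\tfrac14|\Lambda\eta|_0,\qquad
|p_0(y)|_0\leq r_0 .
\end{equation}
The following lemma is the only place where Condition \ref{c2} is used.

\begin{lemma}\label{hedging}
Almost every $z$ belongs to one of the countably many sets $G(\bh,M)$.
\end{lemma}

\noindent\textbf{Proof:} Suppose that $\mathcal B(z)$ has dense range. Approximating a basis
of $E_0$, we find a $d$-dimensional subspace of $\mathcal C$ whose nonzero elements $h$
satisfy
$$
|\pi^F\mathcal B(z)h|_0<\tfrac18|\pi^E\mathcal B(z)h|_0 .
$$
This property of the subspace is open, so it holds for the span of some $\bh$ in our family.
Since $Dp_0(0)\eta=\mathcal B(z)\sum\eta_ih_i$, the map $\Lambda$ is invertible, and the
second inequality in (\ref{good}) holds at $y=0$ with $\frac18$ in place of $\frac14$. As
$p_0$ is $C^1$ and $p_0(0)=0$, all the requirements hold for large $M$. \qed

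\medskip
For $z\in G(\bh,M)$ and $n\geq0$ we define
$$
U_n(z)=\{y:\ |y|\leq1/M,\ |p_j(y)|_j\leq r_j\text{ for }0\leq j\leq n\},
$$
$$
\Psi_n(y)=\pi^Ep_n(y)\in E_n,\qquad
J_n(z)=|\det\Lambda|\;\big|\det A^n(z)|_{E_0}\big| .
$$
Note that $0\in U_n(z)$ and $p_j(0)=0$.

\begin{lemma}\label{disks}
Let $z\in G(\bh,M)$.\\
i) For $y,y'\in U_n(z)$ and $0\leq j\leq n$, the vector $p_j(y)-p_j(y')$ is horizontal, and
\begin{align*}
|p_j(y)-p_j(y')|_j&\leq e^{-\theta(n-j)}|\Psi_n(y)-\Psi_n(y')|_n,\\
|y-y'|&\leq2Me^{-\theta n}|\Psi_n(y)-\Psi_n(y')|_n .
\end{align*}
In particular $\Psi_n$ is injective on $U_n(z)$.\\
ii) On $U_n(z)$ we have $C_1^{-1}J_n(z)\leq|\det D\Psi_n|\leq C_1J_n(z)$, where $C_1$ depends
only on $d$ and $\lambda$.\\
iii) There is $n_M$, independent of $z$, such that
$\Psi_n(U_n(z))=\{u\in E_n:|u|_n\leq r_n\}$ for $n\geq n_M$.
\end{lemma}

\noindent\textbf{Proof:} i) By (\ref{good}), $p_0(y)-p_0(y')$ differs from $\Lambda(y-y')$
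by at most $\frac14|\Lambda(y-y')|_0$. It is therefore horizontal, with norm at least
$3|y-y'|/(4M)$. Now iterate Lemma \ref{cones} i).

ii) In the same way, every vector $Dp_j(y)\eta$ is horizontal and $P_j=\pi^EDp_j(y)$ is
invertible. We have $P_0=(I+S)\Lambda$, where $S$ has operator norm at most $\frac14$ for
$|\cdot|_0$. For $j<n$,
$$
P_{j+1}=A_j(I+S_j)P_j,\qquad S_j=A_j^{-1}\pi^E\,DR_j(p_j(y))\,Dp_j(y)\,P_j^{-1}.
$$
By horizontality $Dp_j(y)P_j^{-1}$ is an isometry for $|\cdot|_j$. So Lemma \ref{charts} and
i) bound the norm of $S_j$ by
$$
\ell_j|p_j(y)|_j\leq\ell_je^{-\theta(n-j)}r_n\leq\tfrac14e^{-(\theta-\eps)(n-j)} .
$$
The eigenvalues of $S_j$ obey the same bound. Hence $|\det(I+S)|\prod_j|\det(I+S_j)|$ is
bounded above and below, uniformly in $n$.

iii) Let $s_0=3/(4M^2)$ and let $u\in E_0$, $|u|_0\leq s_0$. The set
$\{\eta:|\Lambda\eta|_0\leq M^{-2}\}$ lies in the ball $|\eta|\leq1/M$. The map
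$$
\eta\mapsto\Lambda^{-1}\big(u+\Lambda\eta-\pi^Ep_0(\eta)\big)
$$
is a contraction of this set into itself for the norm $|\Lambda\cdot|_0$. Thus $\Psi_0(U_0)$
contains the ball of radius $s_0$, and $s_0\leq r_0$.

Suppose that $\Psi_j(U_j)$ contains the ball of radius $s_j\leq r_j$. On this ball,
$\chi=p_j\circ\Psi_j^{-1}$ is $1$-Lipschitz for $|\cdot|_j$ and $\chi(0)=0$. Put
$s_{j+1}=\min(e^\theta s_j,r_{j+1})$ and let $u'\in E_{j+1}$, $|u'|_{j+1}\leq s_{j+1}$. By
(\ref{delta}),
$$
u\mapsto A_j^{-1}\big(u'-\pi^ER_j(\chi(u))\big)
$$
is a contraction of the ball of radius $s_j$ into itself. Its fixed point gives $y\in U_j$
with $\Psi_{j+1}(y)=u'$. The vector $p_{j+1}(y)$ is horizontal, so its norm is $|u'|_{j+1}$
and $y\in U_{j+1}$.

Since $r_{j+1}\leq e^\theta r_j$, induction gives $s_n=\min(e^{\theta n}s_0,r_n)$. This equals
$r_n$ as soon as $e^{\theta n}s_0\geq1$. \qed

\medskip
By a change of variables, i) and ii) give
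\begin{equation}\label{volU}
\vol U_n(z)\leq C_1\frac{\vol\{u\in E_n:|u|_n\leq r_n\}}{J_n(z)}\leq\frac{C}{J_n(z)} .
\end{equation}

We now move the hedge to the remote past. Fix $G=G(\bh,M)$ with $\Pb(G)>0$. Fix $\ell_*$
such that $\Gamma=\{z\in\Z_0:\ell(z)\leq\ell_*\}$ has positive probability, and put
$$
\rho=\frac{\delta}{4\ell_*^2},\qquad D(z)=\{u\in E(z):|u|_z\leq\rho\}.
$$
After removing an invariant null set from $\Z_0$, every backward orbit in $\Z_0$ visits both
$G$ and $\Gamma$ infinitely often. Let $z\in\Gamma$ and $u\in D(z)$. Call $n\geq n_M$
\emph{admissible} for $z$ if $T^{-n}z\in G$. For such $n$, Lemma \ref{disks} gives a unique
$y\in U_n(T^{-n}z)$ with $\Psi_n(y)=u$. We set
$$
\zeta_n(z,u)=T^n\big((T^{-n}z)^y\big).
$$
The noise of $\zeta_n(z,u)$ differs from that of $z$ only at the index $-n-1$.

\begin{lemma}\label{plaques}
i) As $n\to\infty$ through admissible values, $\zeta_n(z,u)$ converges in $\Z$ to a point
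$\zeta(z,u)\in\leaf(z)$. The map $u\mapsto x_0(\zeta(z,u))$ is Lipschitz, and
$\pi^E\big(x_0(\zeta(z,u))-x_0(z)\big)=u$.\\
ii) Let $z\in\Z_0$ and $z'\in\leaf(z)$. For all sufficiently large $n$ with
$T^{-n}z\in\Gamma$, we have $T^{-n}z'=\zeta(T^{-n}z,u)$ for some $u\in D(T^{-n}z)$.
\end{lemma}

\noindent\textbf{Proof:} i) The displacements $p^n_j=x_j(\zeta_n(z,u))-x_j(z)$ form a chart
orbit on $[-n,0]$. They satisfy $\pi^Ep_0^n=u$ and $|p^n_j|_j\leq\rho e^{\theta j}$. For
admissible $n<n'$, Lemma \ref{cones} ii) gives
$$
|p^n_j-p^{n'}_j|_j\leq2\rho\,e^{(2\eps-\theta)n},\qquad-n\leq j\leq0 .
$$
So the states with index $j\leq0$ converge. Those with $j>0$ converge by continuity of $f$,
and each noise coordinate is eventually that of $z$. The limiting displacement is a chart
orbit on $(-\infty,0]$, bounded by $\rho e^{\theta j}$. As $\theta>\lambda/2$, the limit lies
in $\leaf(z)$. The remaining assertions pass to the limit from Lemma \ref{disks} i).

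ii) Put $p'_j=x_j(z')-x_j(z)$. We have $\ell_j\leq\ell_0e^{\eps|j|}$. By (\ref{leaf}), for
all sufficiently negative $j$,
$$
|p'_j|_j\leq e^{\lambda j/3}\leq\min(r_j,\rho).
$$
Let $-n$ be such an index with $T^{-n}z\in\Gamma$, and let $u=\pi^Ep'_{-n}$. Apply
Lemma \ref{cones} ii) on $[-n',-n]$ to $(p'_j)$ and to the chart orbit given by
$\zeta(T^{-n}z,u)$. Their difference is at most
$$
e^{2\eps n'}\big(e^{-\lambda n'/3}+\rho e^{-\theta(n'-n)}\big),
$$
which tends to $0$ as $n'\to\infty$. The two trajectories therefore agree up to time $-n$.
They have the same noise, so they agree at all times. \qed

\medskip
For $z\in\Gamma$, let $\sigma_z$ be the image under $\zeta(z,\cdot)$ of normalized Lebesgue
measure on $D(z)$. The map $\zeta$ is Borel, being a pointwise limit of Borel maps. We can
therefore define the nonzero finite measure
$$
\sigma=\int_\Gamma\sigma_z\,\Pb(dz).
$$
The central step is the following comparison.

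\begin{lemma}\label{domination}
There is a constant $C$ such that $\sigma\leq C\,\Pb$.
\end{lemma}

\noindent\textbf{Proof:} Let $\varphi\geq0$ be bounded and continuous on $\Z$. For
$z\in\Gamma$ and admissible $n$, let $\varphi_n(z)$ be the average of $\varphi(\zeta_n(z,u))$
over $u\in D(z)$. We first show that for all large $n$
\begin{equation}\label{finite n}
I_n:=\Ex\big[1_G(T^{-n}z)\,1_\Gamma(z)\,\varphi_n(z)\big]\leq C\,\Ex\varphi ,
\end{equation}
with $C$ independent of $n$ and $\varphi$.

Put $G_n=G\cap T^{-n}\Gamma$. For $z\in G_n$ let
$U_n'(z)=\{y\in U_n(z):|\Psi_n(y)|_n\leq\rho\}$. Lemma \ref{disks} gives
$$
\varphi_n(T^nz)\leq\frac{C_1J_n(z)}{\vol D(T^nz)}\int_{U'_n(z)}\varphi(T^nz^y)\,dy .
$$
The ball of radius $r_n\leq1$ in $E_n$ has volume at most $\rho^{-d}\vol D(T^nz)$. By
(\ref{volU}) and the invariance of $\Pb$, it follows that
$$
I_n\leq C\int_{\R^d}\Ex\Big[\frac{1\{z\in G_n,\ y\in U'_n(z)\}}{\vol U_n(z)}\,
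\varphi(T^nz^y)\Big]dy .
$$
For each $y$ we apply (\ref{cm}). With
$$
X(z)=\{y:\ z^{-y}\in G_n,\ y\in U'_n(z^{-y})\},
$$
we obtain
\begin{equation}\label{swap}
I_n\leq C\,\Ex\Big[\varphi(T^nz)\int_{X(z)}
\frac{e^{y\cdot Y(z)}}{\vol U_n(z^{-y})}\,dy\Big].
\end{equation}
If $y\in X(z)$, then $|y|\leq1/M$ and $|Y(z)|\leq M+1/M$, so $y\cdot Y(z)\leq2$.

We claim that, for $n$ large,
\begin{equation}\label{claim}
y,y'\in X(z)\quad\Longrightarrow\quad y-y'\in U_n(z^{-y}).
\end{equation}
By Lemma \ref{disks} i), both $|y|$ and $|y'|$ are at most $2Me^{-\theta n}$. Hence
$|y-y'|\leq1/M$ for large $n$, uniformly in $z$. The same lemma, applied at $z^{-y}$ and at
$z^{-y'}$, shows that $x_j(z^{-y})$ and $x_j(z^{-y'})$ both lie within
$2\rho e^{-\theta(n-j)}$ of $x_j(z)$ in the norm of $H$, for $0\leq j\leq n$. Now use the
charts along the orbit of $z^{-y}$, for which $\ell_j\leq\ell_*e^{\eps(n-j)}$. We get
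$$
|x_j(z^{-y'})-x_j(z^{-y})|_j\leq4\rho\,\ell_je^{-\theta(n-j)}
\leq\frac{\delta}{\ell_j}\,e^{(2\eps-\theta)(n-j)}\leq r_j .
$$
Since $z^{-y'}=(z^{-y})^{y-y'}$, this proves (\ref{claim}).

By (\ref{claim}), $\vol X(z)\leq\vol U_n(z^{-y})$ for every $y\in X(z)$. The inner integral
in (\ref{swap}) is therefore at most $e^2$, and (\ref{finite n}) follows.

Let $\bar\varphi(z)=\int\varphi\,d\sigma_z$. By Lemma \ref{plaques} i) and dominated
convergence,
$$
I_n-\Ex\big[1_G(T^{-n}z)1_\Gamma(z)\bar\varphi(z)\big]\to0 .
$$
By the ergodic theorem, the Ces\`aro means of the last expectation converge to
$\Pb(G)\int\varphi\,d\sigma$. Thus $\Pb(G)\int\varphi\,d\sigma\leq C\,\Ex\varphi$. As $\Z$ is
Polish, this inequality extends from continuous functions to Borel sets. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th srb}}
The maps $f^n_z$ are locally Lipschitz on a separable space, so they send $\Hd$-null sets to
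$\Hd$-null sets.

Suppose that $\Pb(S)=0$. By Lemma \ref{domination}, $\sigma(T^{-n}S)=0$ for every $n$. So for
almost every $z$, and every $n$ with $T^{-n}z\in\Gamma$, the set
$$
O_n=\{u\in D(T^{-n}z):\ \zeta(T^{-n}z,u)\in T^{-n}S\}
$$
is Lebesgue null. By Lemma \ref{plaques} ii), $x_0(S\cap\leaf(z))$ is covered by the images
of the sets $O_n$ under the locally Lipschitz maps
$u\mapsto f^n_{T^{-n}z}\big(x_0(\zeta(T^{-n}z,u))\big)$. Hence $S$ is thin at $z$.

Conversely, suppose that $S$ is thin at almost every point and that $\Pb(S)>0$. Choose a Borel
set $S'\subset S$ of positive probability such that $S$ is thin at each point of $S'$.
Thinness depends only on the leaf, so $S'$ is thin at every point of $\Z$. By the first
observation the same is true of $S''=\bigcup_{n\geq0}T^nS'$.

For $z\in\Gamma$, the set of $u$ with $\zeta(z,u)\in S''$ lies in the image of
$x_0(S''\cap\leaf(z))$ under the Lipschitz map $x\mapsto\pi^E(x-x_0(z))$. It is thus null, and
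$\sigma(S'')=0$. On the other hand $\Pb(S'')=1$ by ergodicity, so
$\sigma(\Z\setminus S'')=0$ by Lemma \ref{domination}. This contradicts $\sigma\neq0$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor dim}}
For $z\in\Z_0$ put
$$
\tau_z=\sum_{n\geq0}2^{-n}1_\Gamma(T^nz)\,(T^{-n})_*\sigma_{T^nz}.
$$
This measure is carried by trajectories having the noise of $z$. Let $S\subset H$ be Borel
with $\Hd(S)=0$. Then $\tau_z(x_0\in S)=0$, because in the $n$-th term the relevant parameters
$u$ lie in the null set $\pi^E(f^n_z(S)-x_n)$.

By Lemma \ref{domination}, $\int\tau_z\,\Pb(dz)=\psi\,\Pb$, where
$\psi=\sum_n2^{-n}(d\sigma/d\Pb)\circ T^n$. By ergodicity $\psi>0$ almost surely. Let
$\Pb_\omega$ be the conditional law of $z$ given the noise. Uniqueness of disintegration gives
$$
\psi\,\Pb_\omega=\int\tau_z\,\Pb_\omega(dz)
$$
for almost every $\omega$. For such $\omega$, with $\psi>0$ $\Pb_\omega$-almost surely, we
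get $\mu_\omega(S)=\Pb_\omega(x_0\in S)=0$ for all the sets $S$ above. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th entropy}}
In both parts we describe the orbit by a sequence of points of $\mathcal D$, and estimate the
entropy of the description.

\emph{1) The upper bound.} Only Condition \ref{c1} is assumed here. Fix a finite partition
$\xi$, an integer $t\geq1$ and $s\in(0,1]$. Let $c_0$ be the first point of $\mathcal D$
within $s$ of $x_0$. Given $c_i$, within $s$ of $x_{it}$, take a minimal cover of
$f^t_{T^{it}z}(B(c_i,s))$ by balls of radius $s$. Let $c_{i+1}$ be its first center within $s$
of $x_{(i+1)t}$. The cover is determined by $c_i$ and $\Wp$, and
$B(c_i,s)\subset B(x_{it},2s)$. Hence
$$
\Ent(c_{i+1}\,|\,c_i,\Wp)\leq a_t(s):=\Ex\log N\big(f^t_z(B(x_0,2s)),s\big).
$$

Next we show that
$$
b_t(s):=\sup_i\Ent\big(\xi_{it}^{it+t-1}\,|\,c_i,\Wp\big)\to0\qquad\text{as }s\to0 .
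$$
The label $\xi_0^{t-1}$ is a Borel function of $(x_0,\omega_0,\dots,\omega_{t-1})$ with
finitely many values. Given $\beta>0$, its level sets contain compact sets of total
probability at least $1-\beta$. Suppose that $2s$ is smaller than their mutual distances.
Then the label of the $i$-th block can be guessed from $c_i$ and the noise, with probability
of error at most $\beta$. Fano's inequality gives the assertion.

By the chain rule,
$$
\Ent(\xi_0^{nt-1}\,|\,c_0,\Wp)\leq n\big(a_t(s)+b_t(s)\big).
$$
Conditioning on $c_0$ does not change the entropy rate. Indeed, for every finite
$\mathcal D'\subset\mathcal D$,
$$
\Ent(\xi_0^{n-1}\,|\,\Wp)\leq\Ent(\xi_0^{n-1}\,|\,c_0,\Wp)+\log(\#\mathcal D'+1)
+n\,\Pb(c_0\notin\mathcal D')\log\#\xi .
$$
Therefore $t\,h(\xi)\leq a_t(s)+b_t(s)$. Let $s\to0$. Differentiability of $f^t_z$, the bound
(\ref{cover}) and Fatou's lemma give
\begin{equation}\label{ruelle}
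h(\xi)\leq\Ex\Big[\tfrac1t\log N\big(A^t(z)B(0,2),\tfrac12\big)\Big].
\end{equation}

Let $d'$ be the number of nonnegative exponents. Almost surely $s_{d'+1}(A^t)\to0$. So for
large $t$ the covering number in (\ref{ruelle}) is at most
$\prod_{i\leq d'}(1+Cs_i(A^t))$. The integrand thus has upper limit at most $\Sigma$. Covering
the successive images one step at a time by balls of radius $\frac14$, we see that the
integrand is also at most $Ct^{-1}\sum_{j<t}L_1(T^jz)^\alpha$. These averages are uniformly
integrable. Letting $t\to\infty$ gives $h(\xi)\leq\Sigma$.

\emph{2) The lower bound.} We assume Condition \ref{c2}, and may suppose that $d\geq1$. Fix
a small $\beta>0$. For an integer $a\geq1$ put
$$
\kappa_j=\max\big(a,\lceil\log_2(2\ell_j^2/\delta)\rceil\big).
$$
Then $|\kappa_{j+1}-\kappa_j|\leq1$ and $2\cdot2^{-\kappa_j}\leq\delta/\ell_j^2$. Given a
compact set $H_0\subset H$, call the time $j$ \emph{regular} if $\kappa_j=a$ and $x_j\in H_0$.
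Choose $a$ and $H_0$ so that a given time is regular with probability at least $1-\beta$. Let
$\xi$ consist of $H\setminus H_0$ and of finitely many cells of diameter at most $2^{-a-1}$
which partition $H_0$. To each of the latter attach a point of $\mathcal D$ lying within
$2^{-a}$ of all its points.

We define $c_j\in\mathcal D$ with $\|x_j-c_j\|\leq2^{-\kappa_j}$ as follows. Let $c_0$ be the
first such point. If $j\geq1$ is regular, let $c_j$ be the point attached to $\xi_j$.
Otherwise take a minimal cover of
$f\big(B(c_{j-1},2^{-\kappa_{j-1}}),\omega_{j-1}\big)$ by balls of radius $2^{-\kappa_j}$, and
let $c_j$ be its first center within $2^{-\kappa_j}$ of $x_j$. By (\ref{cover}), this cover
has at most $\exp(CL_1(T^{j-1}z)^\alpha)$ elements.

Put $\Theta_j=(c_j,\kappa_j)$. Let $\iota_j$ record the value of $\kappa_j-\kappa_{j-1}$ and
whether $j$ is regular. It takes at most six values, one of which has probability at least
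$1-2\beta$. Given $\iota_j,\Theta_{j-1},\xi_j$ and $\Wp$, the variable $\Theta_j$ is determined
if $j$ is regular. Otherwise it is determined by the choice of an element in a known cover.
By the Cauchy--Schwarz inequality,
$$
\Ent(\Theta_j\,|\,\Theta_{j-1},\xi_j,\Wp)\leq\Ent(\iota_j)
+C\beta^{1/2}(\Ex L_1^{2\alpha})^{1/2}\leq o(\beta^0),
$$
where $o(\beta^0)$ denotes a quantity which depends only on $\beta$ and tends to $0$ with it.
With $\Theta_1^n=(\Theta_1,\dots,\Theta_n)$, the chain rule gives
\begin{equation}\label{code}
\Ent(\Theta_1^n\,|\,\Theta_0,\Wp)\leq\Ent(\xi_0^n\,|\,\Wp)+n\,o(\beta^0).
\end{equation}

Let $m_n(z)$ be the conditional probability, given $\Theta_0$ and $\Wp$, of the value which
$\Theta_1^n$ takes at $z$. The left side of (\ref{code}) is $\Ex[-\log m_n]$. We claim that
\begin{equation}\label{smb}
\liminf_{n\to\infty}-\tfrac1n\log m_n\geq\Sigma\qquad\text{almost surely.}
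\end{equation}
By Lemma \ref{hedging}, it is enough to prove this on each set $G(\bh,M)$.

Let $\mathcal G$ be the $\sigma$-algebra generated by $z^{-Y(z)}$. It contains $\Wp$. The
conditional law given $\mathcal G$, at the point $z$, is the image under $y\mapsto z^y$ of a
Gaussian measure whose density is at most $1$. Partition $\R^d$ into cubes of diameter $1/M$.
Let $\mathcal G'$ be generated by $\mathcal G$, by $\Theta_0$ and by the cube containing $Y$.
Define $m_n'$ like $m_n$, but conditioning on $\mathcal G'$.

Let $z\in G(\bh,M)$, and suppose that $z^y$ has the same cube and the same
$\Theta_0,\dots,\Theta_n$ as $z$. Then $|y|\leq1/M$ and
$\|p_j(y)\|\leq\delta/\ell_j^2$ for $j\leq n$, so $y\in U_n(z)$. By (\ref{volU}), almost
everywhere on $G(\bh,M)$,
$$
m_n'(z)\leq\frac{\vol U_n(z)}{m_*(z)}\leq\frac{C}{m_*(z)J_n(z)} .
$$
Here $m_*(z)$ is the conditional probability, given $\mathcal G$, of the cube and of the value
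of $\Theta_0$ at $z$. It is almost surely positive and does not depend on $n$. By
Theorem \ref{met}, $n^{-1}\log J_n\to\Sigma$. So (\ref{smb}) holds on $G(\bh,M)$ with $m_n'$ in
place of $m_n$.

Since $\mathcal G'$ contains $\sigma(\Theta_0)$ and $\Wp$, summing over the values of
$\Theta_1^n$ gives $\Ex[m_n/m_n']\leq1$. By Markov's inequality and the Borel--Cantelli lemma,
almost surely $m_n\leq n^2m_n'$ for all large $n$. This proves (\ref{smb}).

Fatou's lemma, (\ref{smb}) and (\ref{code}) now give
$h_\mu\geq h(\xi)\geq\Sigma-o(\beta^0)$. Let $\beta\to0$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th ns}}
By Proposition \ref{prop ns}, Conditions \ref{c1} and \ref{c2} hold. Apply
Theorems \ref{th srb} and \ref{th entropy} and Corollary \ref{cor dim}. \qed

\appendix
\section{Auxiliary results}\label{app}

\noindent\textbf{Proof of Lemma \ref{charts}}
For $u\in E(z)$ and $v\in F(z)$ put
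$$
|u|_z=\sum_{n\geq0}e^{n(\lambda-\eps)}\|A^{-n}(z)u\|,\qquad
|v|_z=\sum_{n\geq0}e^{-n\eps}\|A^n(z)v\|,
$$
and $|u+v|_z=\max(|u|_z,|v|_z)$. The series converge by Theorem \ref{met}. Statement ii) and
the bound $\|q\|\leq2|q|_z$ follow directly. Define
$$
K_E=\sup_{n\geq0}e^{n(\lambda-\eps/2)}\|A^{-n}\|,\qquad
K_F=\sup_{n\geq0}e^{-n\eps/2}\|A^n|_F\| .
$$
Each of these functions $K$ is finite, is at least $1$, and satisfies
$$
\log K-\log K\circ T\leq\log^+\|A\| .
$$
The right side is integrable. By Birkhoff's theorem, $n^{-1}\log K\circ T^n$ therefore has
almost sure limits, possibly infinite, as $n\to\pm\infty$. These limits are $0$, since the
sequence tends to $0$ in probability. So $K_E$ and $K_F$ are tempered. The projections are
tempered too, hence $|q|_z\leq K_0(z)\|q\|$ for a tempered function $K_0\geq1$.

The function $L_1$ is tempered because $\log L_1$ is integrable. Put
$$
K_1=K_0+4L_1\,K_0\circ T,\qquad\ell(z)=\sup_{n\in\mathbb Z}e^{-\eps|n|}K_1(T^nz).
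$$
Then i) holds. If $|p|_z\leq r(z)$, then $\|p\|\leq1/L_1$, and Condition \ref{c1} b) gives
$$
|DR_z(p)q|_{Tz}\leq K_0(Tz)L_1\|p\|\,\|q\|\leq\ell(z)|p|_z|q|_z .
$$
Discarding an invariant null set, we may take all these objects to be Borel. \qed

\medskip
\noindent\textbf{Proof of Proposition \ref{prop ns}}
Let $\|\cdot\|_s$ be the norm of $H^s$, and write $[u,v]=b(u,v)+b(v,u)$. We have
$\langle b(u,v),v\rangle=0$. H\"older's inequality and the Sobolev embeddings give
\begin{equation}\label{bil}
\begin{gathered}
|\langle b(v,u),v\rangle|\leq C\|u\|_1\|v\|^{3/2}\|v\|_1^{1/2},\\
\|b(u,v)\|\leq C\|u\|_1\|v\|_1,\qquad\|b(u,v)\|_{-3/2}\leq C\|u\|\,\|v\| .
\end{gathered}
\end{equation}

\emph{1) Moments.} It\^o's formula gives
$$
\|w_t\|^2+\tfrac32\nu\int_0^t\|w_s\|_1^2\,ds\leq\|w_0\|^2+Ct+\mathcal M_t ,
$$
where $\mathcal M$ is a martingale with $d\langle\mathcal M\rangle_t\leq C\|w_t\|^2dt$. For
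small $\eta>0$ and deterministic $w_0$, It\^o's formula also gives
$\Ex e^{\eta\|w_1\|^2}\leq e^{-1}e^{\eta\|w_0\|^2}+C$. Hence every stationary measure of the
chain integrates $e^{\eta\|x\|^2}$. By the exponential martingale inequality, when $w_0$ has
law $\mu$, the variable
$$
\sup_{t\leq n}\|w_t\|^2+\int_0^n\|w_t\|_1^2\,dt
$$
has a finite exponential moment. Since $4/3<2$, it follows that for every constant $C_0$
$$
\Xi_n=\exp\Big(C_0\int_0^n\|w_t\|_1^{4/3}dt\Big)
$$
has finite moments of all orders.

\emph{2) Condition \ref{c1}.} Let $w'$ be another solution with the same noise, and put
$v=w'-w$. Then $\partial_tv=\nu\Delta v+b(w',v)+b(v,w)$. By (\ref{bil}),
$$
\frac{d}{dt}\|v\|^2+\nu\|v\|_1^2\leq C\|w\|_1^{4/3}\|v\|^2 .
$$
For $C_0$ large enough this yields
\begin{equation}\label{diff}
\sup_{t\leq n}\|v_t\|^2+\nu\int_0^n\|v_t\|_1^2\,dt\leq2\,\Xi_n^2\|v_0\|^2 .
\end{equation}
The same estimate holds, from any initial time, for the linearized equation
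$\partial_tv=\nu\Delta v+[w,v]$. We denote the solution operator of this equation by
$\mathcal J_{s,t}$.

The heat semigroup maps $H^{-3/2}$ to $H^{1/4}$ with norm at most $Ct^{-7/8}$. Duhamel's
formula, (\ref{bil}) and (\ref{diff}) give, for $\|v_0\|\leq2$,
$$
\|v_n\|_{1/4}\leq C_n\Big(1+\sup_{t\leq n}\|w_t\|+\Xi_n\Big)\Xi_n\|v_0\| .
$$
This is a), with $V=H^{1/4}\cap H$. The unit ball of $V$ lies within $1/(2R)$ of a ball in a
space of dimension at most $CR^8$, so we can take $\alpha=9$.

Let $n=1$ and $\|v_0\|\leq1/\Xi_1$. By (\ref{diff}), $\int_0^1\|v_t\|_1^2dt\leq C$. So the
quantity $\Xi_1$ associated with $w'$ is at most $C\,\Xi_1^2$. Let $\mathcal J'$ be the
linearized flow along $w'$. For $q\in H$,
$$
\|(\mathcal J'_{0,1}-\mathcal J_{0,1})q\|
=\Big\|\int_0^1\mathcal J'_{t,1}[v_t,\mathcal J_{0,t}q]\,dt\Big\|
\leq C\,\Xi_1^4\|v_0\|\,\|q\| .
$$
This gives b), after enlarging $L_1$. Finally $\|[w,q]\|\leq C\|w\|_1\|q\|_1$ and
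$\|w\|_1\in L^2(0,1)$. These are the hypotheses of the classical backward uniqueness theorem
(\S III.6 of \cite{Te}), which gives c).

\emph{3) Condition \ref{c2}.} We follow the idea of \cite{MP}. Let $W$ be the driving path on
$[0,1]$. We have
\begin{equation}\label{duhamel}
D_\omega f(w_0,W)h=\int_0^1\mathcal J_{s,1}Q\dot h(s)\,ds .
\end{equation}
For almost every path, the quadratic covariation of $W_i$ and $W_j$ on $[0,t]$ along dyadic
partitions equals $\delta_{ij}t$ for all $t$. Fix such a path and any $w_0$. Let $\phi$ be
orthogonal to the range of (\ref{duhamel}), and put $\phi_s=\mathcal J_{s,1}^*\phi$.

Let $\mathcal N$ be the space of real trigonometric polynomials $u$ of mean zero such that
$\langle\phi_s,u\rangle=0$ for all $s\in(0,1)$. By (\ref{duhamel}), every $Q_i$ belongs to
$\mathcal N$. Let $u\in\mathcal N$ and differentiate in $s$. With $\tilde w=w-QW$ we obtain
$$
\big\langle\phi_s,\nu\Delta u+[\tilde w_s,u]\big\rangle
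+\sum_iW_i(s)\big\langle\phi_s,[Q_i,u]\big\rangle=0 .
$$
By parabolic regularity, $\phi_s$ and $\tilde w_s$ are locally Lipschitz on $(0,1)$, with
values in $H^1$. So all the scalar products above are locally Lipschitz functions of $s$. On a
dyadic interval compactly contained in $(0,1)$, the quadratic variation of the left side is
therefore
$$
\sum_i\int\big\langle\phi_s,[Q_i,u]\big\rangle^2ds .
$$
It must vanish. Hence $[Q_i,u]\in\mathcal N$ for every $i$.

We complexify $\mathcal N$ and use the identity
$$
[e^{ij\cdot x},e^{ik\cdot x}]=\pm(j^\perp\cdot k)\big(|j|^{-2}-|k|^{-2}\big)e^{i(j+k)\cdot x}.
$$
The set of wave vectors $k$ with $e^{ik\cdot x}\in\mathcal N$ thus contains $Z_0$. Together
with $k$ it contains $k+j$, whenever $j\in Z_0$, $j^\perp\cdot k\neq0$ and $|j|\neq|k|$. It is
proved in \S4 of \cite{HM1} that, under Condition \ref{c3}, such a set contains all of
$\mathbb Z^2\setminus\{0\}$. So $\phi_s=0$ on $(0,1)$. Letting $s\to1$ gives $\phi=0$, and the
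range is dense. \qed

\end{document}
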